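# The $u$-invariant of complete local domains in arbitrary residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the **$u$-invariant** of every finitely generated extension of the fraction field of a **complete local domain** whose residue field is finite, $p$-adic, or a higher local field. The dimension is arbitrary, and the **dyadic** case is included. For example, the fraction field of $\mathbb Z_2[[x_1,\dots,x_n]]$ has $u$-invariant $2^{n+2}$. We also obtain the sharp bound for systems of quadratic forms to have a zero-cycle of degree one over these fields. The main step is the construction of **minimal models** for systems of quadratic forms over excellent regular local rings of any dimension.

**Contents**

§0. Introduction/Main results
§1. Minimal systems and polynomial extensions
§2. A lower bound for colengths
§3. Minimal models over regular local rings
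§4. Nonsingular zeros over finite fields
§5. Zeros of systems and the $u$-invariant

## §0. Introduction/Main results

The $u$-invariant $u(L)$ of a field $L$ is the supremum of the dimensions of anisotropic quadratic forms over $L$. It is $2$ for a finite field and $4$ for a $p$-adic field. For fields of arithmetic origin one expects it to double with each further dimension.

**Question A.** *Let $R$ be a complete local domain of dimension $n$ with finite residue field. Is $u(\operatorname{Frac}R)=2^{n+1}$? Does each transcendental variable adjoined to $\operatorname{Frac}R$ double this value?*

For $n=1$ the answer is known. Function fields of non-dyadic $p$-adic curves were treated in [Parimala-Suresh1] and [HHK1]. Using a theorem of [Heath-Brown] on systems of forms, [Leep] proved that $u=2^{m+2}$ for function fields in $m$ variables over any $p$-adic field.

For $n=2$ and odd residue characteristic, the equality $u(\operatorname{Frac}R)=8$ is proved in [Hu]. Results for other residue fields of characteristic different from $2$ are in [HHK2].

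In residue characteristic $2$ the quadratic extensions involved can be wildly ramified. The paper [Parimala-Suresh2] obtains bounds in this setting for complete discretely valued fields and for curves over them. I know of no published answer to Question A for $\mathbb Z_2[[x]]$, nor of one for $n\ge3$ outside equal characteristic $2$.

We answer Question A for a larger class of residue fields. Define **iterated local fields** and their **rank** recursively, as follows.

- A finite field has rank $0$.
- If $S$ is a complete regular local ring of dimension $n$ whose residue field has rank $h$, then $\operatorname{Frac}S$ has rank $n+h$.

Thus $p$-adic fields have rank $1$, and $h$-dimensional local fields with finite last residue field have rank $h$.

**Theorem A (The $u$-invariant).** *Let $R$ be a complete noetherian local domain of dimension $n$ whose residue field is an iterated local field of rank $h$. Let $L$ be a finitely generated extension of $\operatorname{Frac}R$ of transcendence degree $m$. Then*
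$$u(L)=2^{\,n+h+m+1}.$$

There is no assumption on any characteristic. For instance, for every prime $p$, including $p=2$,
$$u\big(\operatorname{Frac}\mathbb Z_p[[x_1,\dots,x_n]]\big)=u\big(\mathbb Q_p((x_1,\dots,x_n))\big)=2^{n+2}.$$
Likewise, the function field of a curve over $\mathbb Q_2\{\!\{t\}\!\}$ has $u$-invariant $16$.

As in [Leep], the statement for one form is deduced from a statement for systems.

**Theorem B (Systems of forms).** *Let $L$ be as in Theorem A, and let $\ell$ be a prime. Any $r$ quadratic forms over $L$ in more than $2^{n+h+m+1}r$ variables have a common nontrivial zero over a cyclic extension of $L$ of $\ell$-power degree. In particular, the projective scheme they define has a **zero-cycle of degree one**. The bound is sharp for every $r$.*

Theorem B does not assert that there is a zero over $L$ itself. It comes from a transfer principle valid for any residue field.

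Call a system of quadratic forms over a field **$c$-minimal** if, for every $t$, a subspace on which $t$ independent linear combinations of the forms vanish has codimension at least $ct$. Call the field **$c$-soluble** if every system that is $c'$-minimal for some $c'>c$ has a nonsingular zero.

**Theorem C (Transfer).** *Let $S$ be an excellent henselian regular local ring of dimension $n$. If its residue field is $c$-soluble, then $\operatorname{Frac}S$ is $2^nc$-soluble.*

Theorem C follows from Hensel's lemma and the next result, whose terms are defined in the Notations.

**Theorem D (Minimal models).** *Let $S$ be an excellent regular local ring. Let $Q$ be an $s$-minimal system over $\operatorname{Frac}S$, and let $0<s'<s$. Then $Q$ is the generic fibre of a system over $S$ which is $s'/2^{\operatorname{ht}\mathfrak p}$-minimal at every prime $\mathfrak p$.*

Over a discrete valuation ring, choosing a model with least degenerate reduction is a classical device; see [Birch-Lewis], [Schmidt], [Kollár] and [Heath-Brown]. Our models are finitely generated modules which need not be free. They are improved one codimension at a time by elementary modifications, in the spirit of [Langton]. The work, done in §1 and §2, is to show that this process stops.

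Theorems D and C are proved in §3. In §4 we give, with proof, the form of Heath-Brown's counting argument that we need. Theorems A and B are deduced in §5.

### Notations

- Rings are commutative and noetherian, and $\operatorname{len}$ denotes length. For a module $Y$, we write $Y[x]$ for the kernel of multiplication by $x$.

- A **system** over a ring $\Lambda$ is a map $Q:V\to W$ between finitely generated $\Lambda$-modules with the following properties: $Q(av)=a^2Q(v)$; the map $B(v,w)=Q(v+w)-Q(v)-Q(w)$ is bilinear; and $Q(V)$ generates $W$. Equivalently, it is a linear surjection from the divided square $\Gamma^2V$ onto $W$. Systems can therefore be base changed along any ring homomorphism.

- For a submodule $K\subset V$, let $Q\langle K\rangle$ be the submodule generated by $Q(K)$. If the $v_i$ generate $K$, it is generated by the $Q(v_i)$ and the $B(v_i,v_j)$. Put
$$A(K)=V/K,\qquad E(K)=W/Q\langle K\rangle .$$
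Both constructions commute with base change, $K$ being replaced by the submodule its image generates. If $a$ annihilates $A(K)$, then $a^2$ annihilates $E(K)$.

- Let $c>0$. A system over a local ring is **$c$-minimal** if
$$\operatorname{len}A(K)\ge c\operatorname{len}E(K)$$
for every $K\subset V$ of finite colength. Over a field this is the condition stated above. A system is $c$-minimal **at a prime** if its localisation there is $c$-minimal. It is **$(s,h)$-minimal** if it is $s/2^{\operatorname{ht}\mathfrak p}$-minimal at every prime $\mathfrak p$ of height at most $h$.

- Over a field, a **nonsingular zero** is a vector $v$ such that $Q(v)=0$ and $B(v,\cdot):V\to W$ is surjective.

- We use **strong approximation** in the following form ([Pfister-Popescu], [Popescu]). Let $(H,\mathfrak m)$ be an excellent henselian local ring. Given a finite system of polynomial equations over $H$ and an integer $a$, there is an integer $\sigma_0$ such that every solution modulo $\mathfrak m^{\sigma_0}$ is congruent modulo $\mathfrak m^a$ to a solution in $H$.

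## §1. Minimal systems and polynomial extensions

We show that each additional dimension costs at most a factor $2$ in the constant of minimality. Inseparable residue field extensions are allowed, which is essential in what follows.

**Lemma 1.1.** *Let $Q$ be a $c$-minimal system over a local ring $(\Lambda,\mathfrak m,\kappa)$. Let $\mathfrak Q$ be a prime of $\Lambda[T_1,\dots,T_m]$ lying over $\mathfrak m$, whose image in $\kappa[T_1,\dots,T_m]$ has height $d$. Then the base change of $Q$ is $c/2^d$-minimal at $\mathfrak Q$.*

*Consequently, $(s,h)$-minimality passes from a ring to the localisations of its polynomial rings.*

*Proof.* We use leading terms for the degree-lexicographic order. For a submodule $K\subset V[T]$, let $L_\alpha(K)\subset V$ consist of the coefficients of $T^\alpha$ in those elements of $K$ that involve no larger monomial. Use the same notation for submodules of $W[T]$. Since
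$$Q(vT^\alpha+\text{lower terms})=Q(v)T^{2\alpha}+\text{lower terms},$$
we have
$$Q\langle L_\alpha(K)\rangle\subset L_{2\alpha+\varepsilon}(Q\langle K\rangle)\qquad\text{for all }\varepsilon\in\mathbb N^m. \tag{1.1}$$
In the two cases below, $K$ is the inverse image in $V[T]$ of a submodule of finite colength of $V[T]_{\mathfrak Q}$.

Suppose first that $m=1$ and $d=0$. The modules $L_j(K)$ increase with $j$ and stabilise at some $L$. The image in $A(K)$ of the polynomials of degree $<j$ has length $j\operatorname{len}(V/L)+O(1)$. By dévissage to $\kappa[T]$-modules, the coefficient of $j$ in this Hilbert function is $\operatorname{len}A(K)_{\mathfrak Q}$. The same argument for $E(K)$, together with (1.1), gives $\operatorname{len}E(K)_{\mathfrak Q}\le\operatorname{len}E(L)$. The required inequality therefore follows from the one for $L$.

Suppose next that $d=m$. Then $A(K)$ has finite length over $\Lambda$. Every multi-index is uniquely of the form $2\alpha+\varepsilon$ with $\varepsilon\in\{0,1\}^d$, so (1.1) gives
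$$\operatorname{len}_\Lambda E(K)\le 2^d\sum_\alpha\operatorname{len}E(L_\alpha(K))\le\frac{2^d}{c}\sum_\alpha\operatorname{len}A(L_\alpha(K))=\frac{2^d}{c}\operatorname{len}_\Lambda A(K).$$
Dividing by $[\kappa(\mathfrak Q):\kappa]$ proves the assertion in this case.

In general, choose $m-d$ of the variables forming a transcendence basis of $\kappa(\mathfrak Q)/\kappa$. Apply the first case to them one at a time, and then the second case to the remaining $d$ variables. The final statement follows because $\operatorname{ht}\mathfrak Q=\operatorname{ht}\mathfrak m+d$. ∎

An étale extension and one variable together cost only one factor $2$.

**Lemma 1.2.** *Let $Q$ be a $c$-minimal system over a local ring $(\Lambda,\mathfrak m)$. Let $\Lambda'$ be a filtered colimit of local, essentially étale $\Lambda$-algebras, with all maps local. Then the base change of $Q$ to $\Lambda'[T]$ is $c/2$-minimal at $(\mathfrak m,T)$.*

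*Proof.* A submodule of finite colength is finitely generated, so it descends to some stage of the colimit. The transition maps are flat, local and unramified, so they preserve lengths. We may thus assume that $\Lambda'$ is essentially étale over $\Lambda$.

Given a submodule $K$ of finite colength, choose $\nu$ such that $(\mathfrak m,T)^\nu$ annihilates $A(K)$ and $E(K)$. Write
$$\Lambda'/\mathfrak m^\nu\Lambda'=(\Lambda/\mathfrak m^\nu)[\theta],$$
where $\theta$ is a root of a monic polynomial $f$ and $f'(\theta)$ is a unit.

In $\Lambda'[T]/(\mathfrak m,T)^\nu$, the element $f(\theta+T)$ is a unit times $T$. The subalgebra generated by $\theta+T$ therefore surjects onto the residue field and contains generators of the nilpotent maximal ideal. Hence it is the whole algebra, and $Z\mapsto\theta+T$ defines a surjection from $\Lambda[Z]$.

Let $K^\natural$ be the kernel of the resulting surjection $V[Z]\to A(K)$. Then $A(K^\natural)=A(K)$, and $E(K^\natural)$ surjects onto $E(K)$. Now apply Lemma 1.1 with $d=1$. ∎

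Let $(S,\mathfrak m)$ be an excellent regular local ring with regular parameters $x_1,\dots,x_n$, where $n\ge1$. Put
$$S(u)=S[u_1,\dots,u_n]_{\mathfrak mS[u]},\qquad x=\sum_i u_ix_i,\qquad S'=S(u)/(x).$$
We call $S'$ the **generic section** of $S$. The rings $S(u)$ and $S'$ are excellent and regular, of dimensions $n$ and $n-1$ respectively.

**Lemma 1.3.** *An $(s,h)$-minimal system over $S$ is $(s,h)$-minimal over $S(u)$. If $h\le n-2$, it is also $(s,h)$-minimal over $S'$.*

*Proof.* The first assertion is contained in Lemma 1.1. A non-maximal prime of $S'$ omits some $x_i$. After inverting $x_i$, the equation $x=0$ eliminates $u_i$. So the local ring at that prime is a localisation of a polynomial ring over $S$, and Lemma 1.1 applies again. ∎

## §2. A lower bound for colengths

Say that a finitely generated module has **codimension $\ge h$** if it vanishes at all primes of height $<h$. Given positive integers $\mu(\mathfrak p)$ indexed by the primes of height $h$, define for such a module
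$$e_\mu(Y)=\sum_{\operatorname{ht}\mathfrak p=h}\mu(\mathfrak p)\operatorname{len}Y_{\mathfrak p}.$$

**Proposition 2.1.** *Let $S$ be an excellent regular local ring of dimension $n$, and let $1\le h\le n$. Let $Q$ be an $(s,h-1)$-minimal system over $S$, and let $0<c<s/2^h$. There are positive integers $\mu(\mathfrak p)$ such that*
$$e_\mu(A(K))-c\,e_\mu(E(K))$$
*is **bounded below** as $K$ runs over the submodules for which $A(K)$ has codimension $\ge h$.*

We will reduce this to the following special case.

**Lemma 2.2.** *Let $(S,\mathfrak m)$ be an excellent regular local ring of dimension $n\ge1$, and let $x\in\mathfrak m\setminus\mathfrak m^2$. Suppose that $Q$ is $2c'$-minimal at every prime of height $n-1$. Let $0<c<c'$, and let $D\ge1$ be an integer. Then*
$$\operatorname{len}A(K)-c\operatorname{len}E(K)$$
*is bounded below on the submodules $K$ of finite colength that satisfy $\operatorname{len}(A(K)/xA(K))\le D$.*

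*Proof.* The idea is that a very long module $A(K)$ of this kind is close to a filtered module supported on curves, where the hypothesis applies.

Write $A=A(K)$ and $E=E(K)$, and let $x_1,\dots,x_n$ generate $\mathfrak m$. Since $\mathfrak m^D$ annihilates $A/xA$, each $x_l^{2D}$ annihilates $E/xE$. Thus $\operatorname{len}(E/xE)\le D'$ for an integer $D'\ge D$ independent of $K$. The sequences
$$a_j=\operatorname{len}(x^jA/x^{j+1}A)\le D,\qquad b_j=\operatorname{len}(x^jE/x^{j+1}E)\le D'$$
are non-increasing.

Put $C_0=D+c'D'^2$, and fix a positive integer $g$ with $1+C_0/g\le c'/c$. Set $\sigma=\lceil \operatorname{len}A/g\rceil$. Then $x^{g\sigma}A=0$ and $x^{2g\sigma}E=0$. If $\sigma$ is bounded, then $\operatorname{len}E\le2g\sigma D'$ is bounded too. We may therefore assume that $\sigma$ exceeds any prescribed constant independent of $K$.

Let
$$J=\{\,i:\ 0\le i<2g,\ \ b_{i\sigma}=b_{(i+1)\sigma}\,\}.$$
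At most $D'$ indices in $[0,2g)$ lie outside $J$. Let $H$ be the henselisation of $S$, which is excellent and regular. We write $V_H$ and $W_H$ for the base changes to $H$.

**Claim 1.** *For $\sigma$ sufficiently large, there exist submodules $\widetilde K_0\subset\dots\subset\widetilde K_g=V_H$ and surjections $\pi_i:W_H\to Y_i$, for $i\in J$, with the following properties.*

*(i) $\operatorname{len}\big(V_H/(\widetilde K_i+xV_H)\big)=a_{i\sigma}$.*

*(ii) $x$ is injective on $Y_i$, and $\operatorname{len}(Y_i/xY_i)=b_{i\sigma}$.*

*(iii) $\pi_i$ kills $Q(\widetilde K_j)$ when $2j\le i$, and kills $B(\widetilde K_j,\widetilde K_{j'})$ when $j+j'\le i$.*

*Proof of Claim 1.* We construct such data modulo $x^\sigma$ and then apply strong approximation.

For $0\le i\le g$, put $K_i=\{v\in V:x^{i\sigma}v\in K\}$. The image of $K_i$ in $V/xV$ has colength $a_{i\sigma}$. It therefore contains $\mathfrak m^D(V/xV)$, and its number of generators is bounded independently of $K$. Choose boundedly many $v_{i,l}\in K_i$ whose images generate it.

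For $i\in J$, put $\overline Y_i=x^{i\sigma}E/x^{(i+1)\sigma}E$. The map $w\mapsto x^{i\sigma}w$ gives a surjection $\overline\pi_i:W\to\overline Y_i$. It kills
$$Q(v_{j,l})\quad(2j\le i),\qquad B(v_{j,l},v_{j',l'})\quad(j+j'\le i). \tag{2.1}$$

Since $i\in J$, multiplication by $x^j$ is an isomorphism $\overline Y_i/x\overline Y_i\to x^j\overline Y_i/x^{j+1}\overline Y_i$ for each $j<\sigma$. Computing with the periodic resolution given by $x$ and $x^{\sigma-1}$, we get
$$\operatorname{Tor}^{S/x^\sigma}_{>0}(\overline Y_i,S/x)=0.$$
So a minimal free resolution $\overline G^{(i)}$ of $\overline Y_i$ over $S/x^\sigma$ reduces modulo $x$ to a minimal free resolution of $\overline Y_i/x\overline Y_i$ over the regular ring $S/x$.

Consequently $\overline G^{(i)}$ has length at most $n-1$, and its ranks are at most $2^{n-1}D'$. Moreover each $x_l^{D'}$ annihilates $\overline Y_i/x\overline Y_i$, so multiplication by $x_l^{D'}$ is null-homotopic on $\overline G^{(i)}/x$.

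Now fix presentations of $V$ and $W$. Take as unknowns the coordinates of the $v_{i,l}$, the differentials of complexes $G^{(i)}$ with the above ranks, and the images in $G^{(i)}_0$ of the generators of $W$. Impose the following conditions.

- Consecutive differentials compose to zero.
- Each $x_l^{D'}$ is null-homotopic on $G^{(i)}/x$.
- The relations of $W$, and the elements (2.1), map into the image of $G^{(i)}_1\to G^{(i)}_0$.

With auxiliary unknowns for the homotopies and the memberships, these are polynomial equations over $S$. They depend only on $J$ and on bounded sizes of matrices. Hence **only finitely many systems of equations** occur as $K$ varies.

We have solved these equations modulo $x^\sigma$. For $\sigma$ sufficiently large, strong approximation gives a solution in $H$ congruent to ours modulo $\mathfrak m^{D'+1}$.

Let $\widetilde K_i$ be generated by the new vectors $v_{j,l}$ with $j\le i$. Let $Y_i=H_0(G^{(i)})$, and let $\pi_i$ be the map given by the solution. Then (iii) holds by construction.

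By Nakayama's lemma, the congruence has three consequences:

- The images of $\widetilde K_i$ and $K_i\otimes H$ in $V_H/xV_H$ agree. This gives (i), and also $\widetilde K_g=V_H$.
- The image of $G^{(i)}_1\to G^{(i)}_0$ is unchanged modulo $x$. This gives the length in (ii).
- Each $\pi_i$ is surjective.

Finally, $G^{(i)}/x$ is a complex of free modules of length at most $n-1=\operatorname{depth}(H/x)$. The homotopies show that its homology has finite length. By the acyclicity lemma of Peskine and Szpiro, it is exact in positive degrees. In particular $H_1(G^{(i)}/x)=0$, so $x$ is injective on $Y_i$. This proves Claim 1. ∎

**Claim 2.** *For such $\sigma$ we have $\displaystyle\sum_{0\le i<g}a_{i\sigma}\ge c'\sum_{i\in J}b_{i\sigma}$.*

*Proof of Claim 2.* Put $\widetilde K_i=V_H$ for $i>g$, and form the $H[T]$-submodule
$$\widetilde K=\bigoplus_{i\ge0}\widetilde K_iT^i\subset V_H[T].$$
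The module $E(\widetilde K)$ is graded. By (iii), its part of degree $i$ surjects onto $Y_i$ for $i\in J$.

Let $\mathfrak Q$ be a prime of $H$ of height $n-1$ not containing $x$. It lies over a prime of $S$ of the same height. By (i), each $V_H/\widetilde K_i$ has dimension at most $1$, so it has finite length at $\mathfrak Q$. Lemma 1.2, applied with $\Lambda'=H_{\mathfrak Q}$, gives
$$\sum_{i<g}\operatorname{len}(V_H/\widetilde K_i)_{\mathfrak Q}\ \ge\ c'\sum_{i\in J}\operatorname{len}(Y_i)_{\mathfrak Q}. \tag{2.2}$$

For a finitely generated $H$-module $Y$ with $Y/xY$ of finite length, dévissage gives
$$\operatorname{len}(Y/xY)-\operatorname{len}Y[x]=\sum_{\mathfrak Q}\operatorname{len}\big(H/(\mathfrak Q+xH)\big)\operatorname{len}Y_{\mathfrak Q},$$
where $\mathfrak Q$ runs over the primes just considered. Multiply (2.2) by $\operatorname{len}(H/(\mathfrak Q+xH))$ and sum over $\mathfrak Q$. By (i) the left side is at most $\sum_{i<g} a_{i\sigma}$. By (ii) the right side equals $c'\sum_{i\in J}b_{i\sigma}$. This proves Claim 2. ∎

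Since the sequences $a_j$ and $b_j$ are non-increasing,
$$\operatorname{len}E\le\sigma\Big(D'^2+\sum_{i\in J}b_{i\sigma}\Big),\qquad \sigma\sum_{i<g}a_{i\sigma}\le\sigma D+\operatorname{len}A.$$
Combining these with Claim 2 and the choice of $g$, we obtain
$$c'\operatorname{len}E\ \le\ \operatorname{len}A+C_0\sigma\ \le\ \frac{c'}{c}\operatorname{len}A+C_0 .$$
This proves Lemma 2.2. ∎

*Proof of Proposition 2.1.* We argue by induction on $n$, using the generic section $S'=S(u)/(x)$.

**Case 1: $h<n$.** By Lemma 1.3, the system is $(s,h-1)$-minimal over $S'$. The induction hypothesis gives weights $\mu'$ for $S'$. Define
$$\mu(\mathfrak p)=e_{\mu'}(S'/\mathfrak pS').$$
This is a positive integer, since $S'/\mathfrak pS'$ has dimension $n-h-1$.

For an $S$-module $Y$ of codimension $\ge h$, we have
$$e_\mu(Y)=e_{\mu'}(Y\otimes S')-e_{\mu'}\big((Y\otimes S(u))[x]\big). \tag{2.3}$$
Indeed, both sides are additive, so it suffices to take $Y=S/\mathfrak r$ with $\mathfrak r$ prime. If $\mathfrak r\ne\mathfrak m$, then $x$ is injective on $Y\otimes S(u)$ and the formula follows from the definition. If $\mathfrak r=\mathfrak m$, both sides vanish.

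Given $K$, enlarge it so as to remove the largest submodule of finite length from $A(K)$. This changes nothing at primes of height $h$. Now $\mathfrak m$ is not associated to $A(K)$, so $x$ is injective on $A(K)\otimes S(u)$. By (2.3),
$$e_\mu(A(K))-c\,e_\mu(E(K))\ \ge\ e_{\mu'}(A(K)\otimes S')-c\,e_{\mu'}(E(K)\otimes S').$$
The right side is bounded below by the choice of $\mu'$.

**Case 2: $h=n$.** Take $\mu(\mathfrak m)=1$. Base change to $S(u)$ preserves lengths and $(s,n-1)$-minimality, so we work over $S(u)$.

Let $K$ have finite colength, and define $A,E,a_j,b_j$ as in the proof of Lemma 2.2. Put $(K:x^j)=\{v:x^jv\in K\}$, and let $L_j$ be its image in $V/xV$. Then
$$\operatorname{len}A(L_j)=a_j,\qquad \operatorname{len}E(L_j)\ge b_{2j}\ge b_{2j+1}.$$

We claim that there is an integer $D\ge1$, independent of $K$, such that
$$a_j>D\ \Longrightarrow\ a_j\ge c\,(b_{2j}+b_{2j+1}). \tag{2.4}$$
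If $n=1$, any $D\ge\operatorname{len}(V/xV)$ works. If $n\ge2$, choose $c_1$ with $2c<c_1<s/2^{n-1}$. Lemma 1.3 and the induction hypothesis for $S'$, with $h=n-1$, give $a_j\ge c_1b_{2j}-C$ for a constant $C$. Hence $a_j\ge 2c\,b_{2j}$ once $a_j$ is large, which proves (2.4).

Let $j_0$ be the least index with $a_{j_0}\le D$, and put $K'=(K:x^{j_0})$. Then $A(K')\simeq x^{j_0}A$, and $E(K')$ surjects onto $x^{2j_0}E$. Summing (2.4) over $j<j_0$ gives
$$\operatorname{len}A-c\operatorname{len}E\ \ge\ \operatorname{len}A(K')-c\operatorname{len}E(K').$$
Since $\operatorname{len}(A(K')/xA(K'))=a_{j_0}\le D$, Lemma 2.2 with $c'=s/2^n$ bounds the right side below. ∎

## §3. Minimal models over regular local rings

We now prove Theorems D and C.

*Proof of Theorem D.* Let $n=\dim S$, and choose numbers $s=s_0>s_1>\dots>s_n>s'$, with $s_h$ rational for $h\ge1$.

Take a finitely generated $S$-submodule $V$ spanning the source of $Q$, and let $W$ be the $S$-module generated by $Q(V)$. This model is $(s_0,0)$-minimal.

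Suppose we have an $(s_{h-1},h-1)$-minimal model $V\to W$. Put $c=s_h/2^h$, and take the weights $\mu$ supplied by Proposition 2.1. The function
$$\Phi(K)=e_\mu(A(K))-c\,e_\mu(E(K))$$
is bounded below and takes rational values with bounded denominator. Choose $K$ at which it attains its minimum. The system $K\to Q\langle K\rangle$ agrees with the old one at all primes of height $<h$.

Let $\mathfrak p$ have height $h$, and let $K^\flat\subset K_{\mathfrak p}$ have finite colength. Let $K'$ be the inverse image of $K^\flat$ in $K$. Then $K'_{\mathfrak p}=K^\flat$, and $K'$ agrees with $K$ at every other prime of height at most $h$. Therefore
$$0\le\Phi(K')-\Phi(K)=\mu(\mathfrak p)\Big(\operatorname{len}(K_{\mathfrak p}/K^\flat)-c\operatorname{len}\big(Q\langle K\rangle_{\mathfrak p}/Q\langle K^\flat\rangle\big)\Big).$$
So the new model is $(s_h,h)$-minimal. Taking $h=n$ proves the theorem. ∎

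*Proof of Theorem C.* Let $Q$ be an $s$-minimal system over $\operatorname{Frac}S$, with $s>2^nc$. By Theorem D it has a model $V\to W$ which is $c'$-minimal at the maximal ideal $\mathfrak m$, for some $c'>c$.

Apply the defining inequality to the submodules containing $\mathfrak mV$. It shows that the reduction $V/\mathfrak mV\to W/\mathfrak mW$ is $c'$-minimal, so the reduction has a nonsingular zero. By Nakayama's lemma there is $v\in V$ with
$$Q(v)\in\mathfrak mW,\qquad B(v,V)=W.$$

Choose $e_1,\dots,e_t\in V$ such that the elements $w_j=B(v,e_j)$ generate $W$. Write
$$Q(v)=\sum_ja_jw_j,\qquad Q\Big(\sum_i y_ie_i\Big)=\sum_jP_j(y)\,w_j,$$
where $a_j\in\mathfrak m$ and the $P_j$ are quadratic forms over $S$. Then
$$Q\Big(v+\sum_iy_ie_i\Big)=\sum_j\big(a_j+y_j+P_j(y)\big)w_j .$$

The equations $a_j+y_j+P_j(y)=0$ have the solution $y=0$ modulo $\mathfrak m$, with Jacobian matrix the identity. Since $S$ is henselian, they have a solution with all $y_j\in\mathfrak m$. The resulting vector $v'\equiv v\pmod{\mathfrak mV}$ satisfies $Q(v')=0$ and $B(v',V)=W$. It is a nonsingular zero over $\operatorname{Frac}S$. ∎

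## §4. Nonsingular zeros over finite fields

The next result is a qualitative form of the finite field estimate in [Heath-Brown]. We include a proof, covering characteristic $2$, under exactly the hypothesis we need.

**Proposition 4.1.** *Every **infinite** algebraic extension $k$ of $\mathbb F_p$ is $2$-soluble.*

*Proof.* Let $Q:V\to W$ be $c$-minimal over $k$, with $c>2$. Put $N=\dim V$ and $r=\dim W$. Descend $Q$ to a finite subfield $\mathbb F_q\subset k$, which we may take arbitrarily large. From now on all spaces are over $\mathbb F_q$, and implied constants depend only on $N$ and $r$.

Identify $\lambda\in W^*$ with the form $\lambda\circ Q$, and let $b_\lambda$ be its polar form. Minimality says:

$(*)$ *If a subspace of $W^*$ of dimension $t\ge1$ vanishes on a subspace of $V$, then the latter has codimension at least $2t+1$.*

For a subspace $U\subset V$, let $\operatorname{Rad}_U\lambda$ be the radical of $b_\lambda|_U$. Put
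$$T_U(\lambda)=\{\mu\in W^*:\mu|_{\operatorname{Rad}_U\lambda}=0\},\qquad T'_U(\lambda)=\{\mu\in W^*:b_\mu|_{\operatorname{Rad}_U\lambda}=0\}.$$

**Claim.** *There are $O(q^t)$ elements $\lambda$ with $\dim T'_U(\lambda)=t$. There are also $O(q^t)$ elements $\lambda$ with $\lambda\in T_U(\lambda)$ and $\dim T_U(\lambda)=t$.*

*Proof of the Claim.* Fix a basis of $U$. For each $\lambda_0$ to be counted, there is a decomposition $U=U_1\oplus U_2$ into coordinate subspaces with $U_1$ complementary to $\operatorname{Rad}_U\lambda_0$. There are boundedly many such decompositions, so we fix one.

Whenever $b_\lambda|_{U_1}$ is nondegenerate, let $j_\lambda:U_2\to U$ be the projection along $U_1$ onto the $b_\lambda$-orthogonal complement of $U_1$. It depends rationally on $\lambda$, with bounded degree. The image of $j_{\lambda_0}$ is $\operatorname{Rad}_U\lambda_0$.

Consider the rational map $\lambda\mapsto j_\lambda^*b_\lambda$ for the first count, and $\lambda\mapsto j_\lambda^*\lambda$ for the second. It vanishes at $\lambda_0$. The variation of $j_\lambda$ contributes nothing to its derivative there, because $j_{\lambda_0}$ maps into the radical. So the kernel of the derivative is $T'_U(\lambda_0)$ or $T_U(\lambda_0)$ respectively, and the derivative has rank $r-t$.

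Choose a nonzero Jacobian minor of that size, and fix the other $t$ coordinates of $\lambda$. After clearing denominators, $\lambda_0$ is an isolated solution of $r-t$ polynomial equations of bounded degree in $r-t$ unknowns. Bézout's inequality proves the Claim. ∎

Let $\psi$ be a nontrivial additive character of $\mathbb F_q$, and put
$$G_U(\lambda)=|U|^{-1}\sum_{v\in U}\psi(\lambda(v)).$$
Expanding the square gives
$$|G_U(\lambda)|^2=|U|^{-1}\sum_{v\in\operatorname{Rad}_U\lambda}\psi(\lambda(v)).$$
Thus $G_U(\lambda)=0$ unless $\lambda\in T_U(\lambda)$. In that case $|G_U(\lambda)|=q^{-\rho/2}$, where $\rho$ is the codimension of $\operatorname{Rad}_U\lambda$ in $U$.

Let $d=\operatorname{codim}U$. If $0\ne\lambda\in T_U(\lambda)$ and $t=\dim T_U(\lambda)$, then $(*)$ gives $d+\rho\ge2t+1$. By the Claim,
$$\sum_{\lambda\ne0}|G_U(\lambda)|=O\big(q^{(d-1)/2}\big).$$
The number $Z(U)$ of zeros of $Q$ in $U$ is $q^{N-d-r}\sum_\lambda G_U(\lambda)$. Hence
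$$Z(V)=q^{N-r}\big(1+O(q^{-1/2})\big),\qquad Z(U)=O\big(q^{N-r-(d+1)/2}\big)\quad\text{for }d\ge1. \tag{4.1}$$

It remains to bound the singular zeros. Each lies in $\operatorname{Rad}_V\lambda$ for some $\lambda\ne0$, and therefore in
$$U_\lambda=\{v\in\operatorname{Rad}_V\lambda:\ \mu(v)=0\text{ for all }\mu\in T'_V(\lambda)\}.$$
This is a linear subspace, because these forms $\mu$ are additive on the radical.

Put $t=\dim T'_V(\lambda)$. Then $t\ge1$, since $\lambda\in T'_V(\lambda)$. So $(*)$ gives $\operatorname{codim}U_\lambda\ge2t+1$, and (4.1) gives $Z(U_\lambda)=O(q^{N-r-t-1})$.

Summing over $\lambda$ and using the Claim, we find $O(q^{N-r-1})$ singular zeros. For large $q$ this is less than $Z(V)$. ∎

## §5. Zeros of systems and the $u$-invariant

Say that a field has **property $P(c)$** if, for every $r\ge1$, any $r$ quadratic forms in more than $cr$ variables have a common nontrivial zero.

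**Lemma 5.1.** *(i) A $c$-soluble field has property $P(c)$.*

*(ii) If a field has property $P(c)$, then every finitely generated extension of transcendence degree $m$ has property $P(2^mc)$.*

Part (i) uses a regularisation similar to the one for cubic forms in [Dietmann-Wooley], Proposition 3.3. Part (ii) is the classical Tsen–Lang argument.

*Proof.* (i) Let $V$ be the space of variables, and choose $c'>c$ with $\dim V>c'r$. Choose a subspace $U$ maximising $\dim U-c'\dim Q\langle U\rangle$. The maximum is positive, so $U\ne0$. By maximality, the system $U\to Q\langle U\rangle$ is $c'$-minimal.

If $Q\langle U\rangle=0$, every vector of $U$ is a zero. Otherwise there is a nonsingular zero, and it is necessarily nonzero.

(ii) For a finite extension, expand the forms in a basis. This multiplies the numbers of forms and of variables by the same factor.

For a simple transcendental extension, suppose there are $N>2cr$ variables and that the coefficients are polynomials of degree at most $\delta$. Seeking a zero in polynomials of degree at most $D$ gives $r(2D+\delta+1)$ quadratic equations in $N(D+1)$ unknowns. Property $P(c)$ applies for large $D$. ∎

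**Proposition 5.2.** *Let $F$ be an iterated local field of rank $h$, and let $\ell$ be a prime. Then $F$ has a Galois extension with group $\mathbb Z_\ell$ which is $2^{h+1}$-soluble.*

*Proof.* For a finite field this is Proposition 4.1. We proceed by induction along the construction of $F$.

Let $F=\operatorname{Frac}S$, where $S$ is complete regular local of dimension $n$, with residue field $k$ of rank $h-n$. Let $k_\infty/k$ be a $2^{h-n+1}$-soluble extension with group $\mathbb Z_\ell$. Let $S_\infty$ be the union of the corresponding finite étale local $S$-algebras.

The ring $S_\infty$ is noetherian ([EGA], $0_{\rm III}$, 10.3.1.3). It is henselian and regular of dimension $n$, with residue field $k_\infty$. It is excellent, because a noetherian ind-étale algebra over an excellent ring is excellent ([Greco], Theorem 5.3).

Its fraction field is Galois over $F$ with group $\mathbb Z_\ell$, and is $2^{h+1}$-soluble by Theorem C. ∎

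*Proof of Theorems A and B.* Put $d=n+h+m$. By Cohen's structure theorem, $R$ is finite over a complete regular local subring $S$ with the same residue field. The field $F=\operatorname{Frac}S$ is an iterated local field of rank $n+h$, and $L/F$ is finitely generated of transcendence degree $m$.

Let $F_\infty/F$ be given by Proposition 5.2. By Lemma 5.1, a compositum $LF_\infty$ has property $P(2^{d+1})$. The extension $LF_\infty/L$ is Galois, and its group is a closed subgroup of $\mathbb Z_\ell$. Any zero over $LF_\infty$ is therefore defined over a cyclic extension of $L$ of $\ell$-power degree. This proves the first assertion of Theorem B. Using two different primes $\ell$ gives a zero-cycle of degree one.

Take $r=1$ and $\ell=3$. By Springer's theorem, in any characteristic, an anisotropic quadratic form stays anisotropic over an extension of odd degree ([EKM], Corollary 18.5). Hence $u(L)\le2^{d+1}$.

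For the lower bound, compose the valuations defined by regular systems of parameters in the successive rings that define $F$. Together with the variables $t_i$, this gives a valuation on $F(t_1,\dots,t_m)$ with finite residue field and value group $\mathbb Z^d$.

The field $L$ is finite over such a rational function field. So $L$ has a valuation with finite residue field whose value group $\Gamma$ is free abelian of rank $d$.

Let $\nu(X,Y)$ be a lift of the norm form of the quadratic extension of the residue field. Its values at nonzero vectors are nonzero and have valuation in $2\Gamma$. Choose $a_1,\dots,a_{2^d}\in L^\times$ whose valuations represent $\Gamma/2\Gamma$. The nondegenerate form
$$\sum_{i=1}^{2^d}a_i\,\nu(X_i,Y_i)$$
is anisotropic, because its nonzero summands have distinct valuations. It has dimension $2^{d+1}$, which proves Theorem A.

Finally, take $r$ copies of this form in disjoint sets of variables. By Springer's theorem, they have no common nontrivial zero over any extension of odd degree. This proves the sharpness in Theorem B. ∎

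## References

[Birch-Lewis] Birch, B. J., Lewis, D. J., Systems of three quadratic forms, Acta Arith. 10 (1965), 423–442.

[Dietmann-Wooley] Dietmann, R., Wooley, T. D., Systems of cubic forms: Semistability, minimal models and local solubility, arXiv:2612.43720.

[EGA] Grothendieck, A., Dieudonné, J., Éléments de géométrie algébrique III, première partie, Publ. Math. IHÉS 11 (1961).

[EKM] Elman, R., Karpenko, N., Merkurjev, A., The algebraic and geometric theory of quadratic forms, AMS Colloquium Publications 56, 2008.

[Greco] Greco, S., Two theorems on excellent rings, Nagoya Math. J. 60 (1976), 139–149.

[Heath-Brown] Heath-Brown, D. R., Zeros of systems of $\mathfrak p$-adic quadratic forms, Compositio Math. 146 (2010), 271–287.

[HHK1] Harbater, D., Hartmann, J., Krashen, D., Applications of patching to quadratic forms and central simple algebras, Invent. Math. 178 (2009), 231–263.

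[HHK2] Harbater, D., Hartmann, J., Krashen, D., Refinements to patching and applications to field invariants, Int. Math. Res. Not. (2015), no. 20, 10399–10450.

[Hu] Hu, Y., Division algebras and quadratic forms over fraction fields of two-dimensional henselian domains, Algebra Number Theory 7 (2013), 1919–1952.

[Kollár] Kollár, J., Polynomials with integral coefficients, equivalent to a given polynomial, Electron. Res. Announc. Amer. Math. Soc. 3 (1997), 17–27.

[Langton] Langton, S. G., Valuative criteria for families of vector bundles on algebraic varieties, Ann. of Math. 101 (1975), 88–110.

[Leep] Leep, D. B., The $u$-invariant of $p$-adic function fields, J. Reine Angew. Math. 679 (2013), 65–73.

[Parimala-Suresh1] Parimala, R., Suresh, V., The $u$-invariant of the function fields of $p$-adic curves, Ann. of Math. 172 (2010), 1391–1405.

[Parimala-Suresh2] Parimala, R., Suresh, V., Period-index and $u$-invariant questions for function fields over complete discretely valued fields, Invent. Math. 197 (2014), 215–235.

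[Pfister-Popescu] Pfister, G., Popescu, D., Die strenge Approximationseigenschaft lokaler Ringe, Invent. Math. 30 (1975), 145–174.

[Popescu] Popescu, D., General Néron desingularization and approximation, Nagoya Math. J. 104 (1986), 85–115.

[Schmidt] Schmidt, W. M., Simultaneous $p$-adic zeros of quadratic forms, Monatsh. Math. 90 (1980), 45–65.
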